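\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}

\renewcommand{\epsilon}{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\A{\mathcal{A}}
\def\F{\mathcal{F}}
\def\T{\mathcal{T}}
\def\G{\mathcal{G}}
\def\O{\mathcal{O}}
\def\a{\mathbf{a}}
\def\b{\mathbf{b}}

\title[Fourier decay and positive entropy]{Fourier decay for ergodic measures of positive entropy and their pushforwards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every ergodic measure of positive entropy for a real analytic map of an interval is a Rajchman measure, and that its typical points are normal in every base. The same holds for all analytic circle maps other than $x\mapsto dx+c$, for the Gauss map when the Lyapunov exponent is finite, and for non-linear $C^2$ images of ergodic $\times b$-invariant measures of positive entropy. No Gibbs, Markov or mixing property is assumed, and the map need not be uniformly expanding. These results follow from a theorem about ergodic measures for $C^2$ iterated function systems with arbitrary overlaps. We show that positive entropy cannot be dropped and that no rate of decay holds in this generality. We give applications to sets of multiplicity, continued fractions and measure rigidity.
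\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and results}

A finite Borel measure $\mu$ on $\R$ is called \emph{Rajchman} if its Fourier transform
\[
\widehat\mu(\xi)=\int e^{-2\pi i\xi x}\,d\mu(x)
\]
tends to zero as $|\xi|\to\infty$. This paper asks which invariant measures of one-dimensional dynamical systems have this property. For the linear map $T_b(x)=bx \bmod 1$, invariance gives $\widehat\mu(b^nk)=\widehat\mu(k)$ for $k\in\Z$, so Lebesgue measure is the only example.

Non-linear systems behave very differently. Kaufman \cite{Kau1} and Queff\'elec and Ramar\'e \cite{QR} found measures with polynomial Fourier decay on sets of continued fractions with bounded digits. Such decay was later proved by Jordan and Sahlsten \cite{JS} for a class of Gibbs measures for the Gauss map, by Bourgain and Dyatlov \cite{BD} for Patterson--Sullivan measures, and by Sahlsten and Stevens \cite{SS} for Gibbs measures of totally non-linear expanding maps. Algom, Rodriguez Hertz and Wang \cite{AHW1,AHW2} and Baker and Sahlsten \cite{BS} treated self-conformal measures with overlaps. Baker and Banaji \cite{BB}, and independently Algom et al.\ \cite{AHW2,ACWW}, then showed that for an analytic iterated function system on the line, one non-affine map forces polynomial decay for all non-atomic self-conformal measures. Higher dimensions are studied in \cite{BKS,BY,LR}, and \cite{ABRS,BB2} show how the theory can fail for $C^\infty$ maps.

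All of this work concerns Bernoulli or Gibbs measures and relies on their product structure. Baker and Banaji ask how far their hypotheses on the measure and on the regularity of the maps can be relaxed \cite[Section~5]{BB}. We show that for the Rajchman property the product structure is irrelevant: non-linearity and positive entropy are enough. Invariant measures are always probability measures, and we identify the circle with $[0,1)$.

\begin{thm}\label{t:maps}
Let $f$ be a real analytic map of a compact interval into itself, or a real analytic map of the circle which is not of the form $x\mapsto dx+c$. Let $\mu$ be an ergodic $f$-invariant measure of positive entropy. Then $\mu$ is Rajchman, and $\mu$-almost every point is normal in every integer base.
\end{thm}

The theorem applies, for instance, to the logistic map $x\mapsto ax(1-x)$ for every $a\in(0,4]$. The excluded circle maps with $|d|\geq2$ are genuine exceptions, as the example of $T_b$ shows.

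There is a parallel statement for iterated function systems (IFSs). Let $\Phi=\{\varphi_a\}_{a\in\A}$ be a finite family of $C^2$ maps of $[0,1]$ into itself with $0<|\varphi_a'|<1$. Write $\varphi_\a=\varphi_{a_1}\circ\cdots\circ\varphi_{a_n}$ for a word $\a=(a_1,\dots,a_n)$. Let $\sigma$ be the left shift on $\Omega=\A^\Z$, and for $\omega\in\Omega$ put
\[
\omega|n=(\omega_1,\dots,\omega_n),\qquad \Pi(\omega)=\lim_{n\to\infty}\varphi_{\omega|n}(0).
\]
An \emph{ergodic measure for $\Phi$} is a measure $\mu=\Pi\nu$, where $\nu$ is $\sigma$-invariant and ergodic. Self-conformal measures are those for which $\nu$ is Bernoulli. We write $\dim\mu$ for the essential infimum of $\liminf_{r\to0}\log\mu(B(x,r))/\log r$. Under the open set condition, $\dim\mu>0$ if and only if $\nu$ has positive entropy \cite[Section~4.4]{MU}.

\begin{thm}\label{t:ifs}
Let $\Phi$ be a finite IFS of analytic maps. Suppose that the affine maps among the compositions $\varphi_\a$, if there are any, have a common fixed point. Then every ergodic measure $\mu$ for $\Phi$ with $\dim\mu>0$ is Rajchman, and $\mu$-almost every point is normal in every base.
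\end{thm}

A single non-affine map cannot suffice here, since a self-similar measure for an affine subsystem is itself an ergodic measure for $\Phi$. For affine systems, we recover decay after a non-linear change of variable. For self-similar measures this goes back to Kaufman \cite{Kau2}; see also \cite{MS,BB,ACWW}.

\begin{thm}\label{t:push}
Let $\mu$ be an ergodic measure with $\dim\mu>0$ for a finite IFS of affine maps, for example an ergodic $T_b$-invariant measure of positive entropy. Let $F\colon[0,1]\to\R$ be $C^2$ with $F''\neq0$ $\mu$-almost everywhere. Then $F\mu$ is Rajchman, and $F\mu$-almost every point is normal in every base.
\end{thm}

Normality does not follow from the Rajchman property \cite{Lyo}, and needs a further argument. For linear maps and an independent base, normality for all ergodic measures of positive entropy is Host's theorem and its extensions \cite{Host,HS}. For non-linear maps, the results known to us, such as those of \cite{HS,AHW1,BKPW}, again assume Bernoulli or Gibbs-type structure.

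Unlike those of \cite{BB}, our theorems give no rate of decay. This is unavoidable, and so is the entropy hypothesis.

\begin{prop}\label{p:sharp}
Let $\Phi$ be a finite IFS with at least two maps and with pairwise disjoint images.
\begin{enumerate}
\item Some non-atomic ergodic measure for $\Phi$ is not Rajchman.
\item Let $0<h_0<\log\#\A$, and let $\psi$ be a positive function tending to $0$ at infinity. There is an ergodic $\nu$ with entropy at least $h_0$ such that $\limsup_{\xi\to\infty}|\widehat{\Pi\nu}(\xi)|/\psi(\xi)=\infty$.
\end{enumerate}
\end{prop}

\subsection{Ergodic measures for smooth iterated function systems}

The three theorems come from one statement about countable systems.

\begin{definition}
A \emph{regular IFS} is a finite or countable family $\Phi=\{\varphi_a\}_{a\in\A}$ of $C^2$ maps of $[0,1]$ into itself, with nowhere vanishing derivatives, for which there are $C_0\geq1$ and $\rho\in(0,1)$ such that
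\begin{equation}\label{e:regular}
\|\varphi_\a'\|_\infty\leq C_0\rho^{|\a|}\ \text{ for all words }\a,\qquad
\|\varphi_a''/\varphi_a'\|_\infty\leq C_0\ \text{ for all }a\in\A.
\end{equation}
We define $\Pi$ and ergodic measures as before, requiring in addition that
\begin{equation}\label{e:finite}
\sum_{a\in\A}\nu[a]\log\frac1{\nu[a]}<\infty,\qquad
\sum_{a\in\A}\nu[a]\log\frac1{\|\varphi_a'\|_\infty}<\infty.
\end{equation}
\end{definition}

We say that a measure $\mu$ has \textbf{Property (E)} if, for all real $\theta>1$ and $t\neq0$ and every real sequence $(c_n)$, the sequence $(t\theta^nx+c_n)_{n\geq1}$ is uniformly distributed modulo one for $\mu$-almost every $x$. This implies that $\mu$-almost every point is normal in every base. Our main result is the following.

\begin{thm}\label{t:main}
Let $\mu=\Pi\nu$ be an ergodic measure for a regular IFS, with $\dim\mu>0$. Suppose that
\begin{equation}\label{e:NL}
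\lim_{n\to\infty}\nu\{\omega:\varphi_{\omega|n}''(\Pi(\sigma^n\omega))=0\}=0.
\end{equation}
Then $\mu$ is Rajchman and has Property (E).
\end{thm}

No separation is assumed. Condition \eqref{e:NL} is often immediate. For example, it holds for every $\nu$ if all the maps satisfy $\varphi_a'>0$ and $\varphi_a''>0$. Since the theorem allows arbitrary ergodic measures on a countable alphabet, it can be applied to induced systems, and this removes the need for uniform expansion.

\begin{cor}\label{c:C2}
Let $f$ be a $C^2$ map of a compact interval or of the circle into itself, and let $\mu$ be an ergodic $f$-invariant measure of positive entropy. Suppose that $(f^n)''\neq0$ $\mu$-almost everywhere for all large $n$. Then $\mu$ is Rajchman and has Property (E).
\end{cor}

The measures in Theorems \ref{t:maps}--\ref{t:push} will also be shown to have Property (E).

\subsection{Structure of the paper}
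Section \ref{s:app} contains applications. In Section \ref{s:deduce} we deduce Corollary \ref{c:C2} and Theorems \ref{t:maps}--\ref{t:push} from Theorem \ref{t:main}, and prove Proposition \ref{p:sharp}. Theorem \ref{t:main} is proved in Section \ref{s:main}, which begins with an outline. Section \ref{s:future} lists some questions.

\subsection{Notation}
We write $e(y)=e^{-2\pi iy}$. Both $X=\O(Y)$ and $X\preceq Y$ mean $|X|\leq CY$ for a constant $C$, and $X\approx Y$ means $X\preceq Y\preceq X$. For $\omega\in\Omega$ we put $\omega_{(i,j]}=(\omega_{i+1},\dots,\omega_j)$. For a word $\a$ of length $n$, $[\a]$ is the set of $\omega$ with $\omega|n=\a$. The length of an interval $I$ is $|I|$.

\section{Applications}\label{s:app}

\subsection{The Fourier uniqueness problem}
A subset of the circle is a \emph{set of multiplicity} if some non-trivial trigonometric series converges to zero outside it. A closed set which carries a non-zero Rajchman measure is a set of multiplicity \cite{KL}. The variational principle and Theorem \ref{t:maps} therefore give the following.

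\begin{thm}
Let $f$ be as in Theorem \ref{t:maps}. Every closed $f$-invariant set of positive topological entropy, viewed modulo one, is a set of multiplicity.
\end{thm}

Such a set need not contain a subshift of finite type. It may, for example, be minimal.

\subsection{Continued fractions}

\begin{thm}\label{t:gauss}
Let $\mu$ be an ergodic invariant measure for the Gauss map $x\mapsto1/x\bmod1$, with positive entropy and $\int\log(1/x)\,d\mu<\infty$. Then $\mu$ is Rajchman and has Property (E).
\end{thm}

\begin{proof}
The maps $\varphi_a(x)=1/(a+x)$, $a\in\N$, form a regular IFS. The hypothesis gives $\sum_a\nu[a]\log a<\infty$, which implies both conditions in \eqref{e:finite}. The dimension of $\mu$ is its entropy divided by its Lyapunov exponent \cite[Section~4.4]{MU}, so it is positive. Each $\varphi_\a$ is a non-affine M\"obius map, so $\varphi_\a''$ has no zeros. Theorem \ref{t:main} applies.
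\end{proof}

Thus a random continued fraction whose digits form \emph{any} stationary ergodic process, with positive entropy and $\E\log a_1<\infty$, has a Rajchman law and is almost surely normal in every base.

\subsection{Normal numbers and measure rigidity}

\begin{thm}
Let $f$ be an analytic circle map which is not of the form $x\mapsto dx+c$, let $\mu$ be an ergodic $f$-invariant measure of positive entropy, and let $b\geq2$ be an integer. If $\mu$ is also $T_b$-invariant, then it is Lebesgue measure. Moreover, $\mu$ is singular with respect to every $T_b$-invariant measure that is singular with respect to Lebesgue measure.
\end{thm}

\begin{proof}
In the first case $\widehat\mu(k)=\lim_n\widehat\mu(b^nk)=0$ for all integers $k\neq0$. For the second statement, almost every point for a singular $T_b$-invariant measure is generic for an ergodic measure other than Lebesgue measure. Such a point is not normal in base $b$, whereas $\mu$-almost every point is.
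\end{proof}

Here $f$ need not commute with $T_b$, and may even be analytically conjugate to it. For related rigidity results see \cite{Hoc1,HS}.

\section{Proof of Theorems \ref{t:maps}, \ref{t:ifs} and \ref{t:push}}\label{s:deduce}

In this section we assume Theorem \ref{t:main}. Let $\mathcal R$ be the class of finite measures which are Rajchman and have Property (E).

\begin{lemma}\label{l:band}
The class $\mathcal R$ is closed under invertible affine maps. A finite measure which is absolutely continuous with respect to a countable sum of members of $\mathcal R$ belongs to $\mathcal R$.
\end{lemma}

\begin{proof}
This is clear for Property (E), and for affine images. The Rajchman property is preserved by limits in total variation and by multiplication by trigonometric polynomials. As these are dense in $L^1(\mu)$ for every finite measure $\mu$, the lemma follows.
\end{proof}

\subsection{Proof of Corollary \ref{c:C2} and Theorem \ref{t:maps}}

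\begin{proof}[Proof of Corollary \ref{c:C2}]
In the interval case we extend $f$ to a $C^2$ map of a larger circle. Let $h>0$ be the entropy of $\mu$. Ruelle's inequality \cite{Rue} gives $\chi\coloneqq\int\log|f'|\,d\mu\geq h$, so $\log|f'|\in L^1(\mu)$. By the Brin--Katok theorem \cite{BK}, for almost every $x$ and small enough $\epsilon$, the Bowen ball of length $n$ and radius $\epsilon$ at $x$ has measure at most $e^{-hn/2}$ for large $n$. It contains the ball of radius $\epsilon(2+\|f'\|_\infty)^{-n}$, so $\dim\mu>0$. Let $\tilde\mu$ be the natural extension of $\mu$, a measure on orbits $\tilde x=(x_n)_{n\in\Z}$.

\medskip\noindent\textbf{Part 1. Inverse branches.}
We recall a standard construction; compare \cite{Led}. Put $\epsilon=\chi/10$. By the ergodic theorem, for almost every $\tilde x$ there is $D\geq1$ with
\[
|f'(x_{-n})|\geq D^{-1}e^{-\epsilon n},\qquad |(f^n)'(x_{-n})|\geq D^{-1}e^{(\chi-\epsilon)n}\qquad(n\geq1).
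\]
We claim that there are $r,C>0$, depending only on $D$ and $f$, such that the branch $\psi_n$ of $f^{-n}$ with $\psi_n(x_0)=x_{-n}$ is defined on $B=B(x_0,r)$ and satisfies
\begin{equation}\label{e:pesin}
|\psi_n'|\leq2De^{-(\chi-\epsilon)n},\qquad|\psi_n''/\psi_n'|\leq C.
\end{equation}
We argue by induction, starting from $\psi_0=\mathrm{id}$. The branch of $f^{-1}$ taking $x_{-n}$ to $x_{-n-1}$ is defined on a ball of radius $\approx|f'(x_{-n-1})|^2$, on whose image $|f'|\geq|f'(x_{-n-1})|/2$. If $r$ is small in terms of $D$, this ball contains $\psi_n(B)$. Then $\psi_{n+1}$ is defined on $B$, and
\[
\left|\frac{\psi_{n+1}''}{\psi_{n+1}'}-\frac{\psi_n''}{\psi_n'}\right|
=\frac{|f''\circ\psi_{n+1}|\,|\psi_n'|}{|f'\circ\psi_{n+1}|^2}\preceq D^3e^{-(\chi-3\epsilon)n}.
\]
Summing gives the constant $C$. If $Cr\leq\log2$, then $|\psi_{n+1}'|\leq2|\psi_{n+1}'(x_0)|$ on $B$, which closes the induction.

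\medskip\noindent\textbf{Part 2. Inducing.}
As $\mu$ has no atoms and gives no mass to periodic points, almost every orbit lies in one of countably many sets $P$ of positive measure with the following properties. There are a closed interval $J$ and constants $D,C,n_0$ such that, for all $\tilde x\in P$:
\begin{itemize}
\item $x_0$ lies in the middle third of $J$, and \eqref{e:pesin} holds on $J$;
\item the first return time $R(\tilde x)$ to $P$ is at least $n_0$.
\end{itemize}
Here $n_0$ is so large that $2De^{-(\chi-\epsilon)n_0}\leq1/3$ and $(f^n)''\neq0$ almost everywhere for $n\geq n_0$. The second property is arranged by restricting $x_0$ to a short interval.

Let $T\colon P\to P$ be the first return map, which is ergodic for the normalised restriction $\tilde\mu_P$. For $\tilde x\in P$, let $a(\tilde x)$ be the branch of $f^{-R(\tilde x)}$ on $J$ that takes $x_{R(\tilde x)}$ to $x_0$, labelled by $R(\tilde x)$. It is one of the branches $\psi_n$ attached to $T\tilde x$. Hence its derivative is at most $1/3$ in modulus, and it maps $J$ into $J$.

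Distinct branches with label $R$ have disjoint images, each of length at least $|J|\,\|f'\|_\infty^{-R}$. So there are at most $\|f'\|_\infty^R$ of them. After rescaling $J$, the branches which occur form a regular IFS. Let $\nu$ be the law of $\omega_i=a(T^{i-1}\tilde x)$, $i\in\Z$. It is ergodic, and $\Pi(\omega)=x_0$. By Kac's lemma $R$ is integrable, so its distribution has finite entropy, and \eqref{e:finite} follows from the bounds just given.

The measure $\Pi\nu$ is at most a constant multiple of $\mu$, so it has positive dimension. If $\varphi_{\omega|n}''(\Pi(\sigma^n\omega))=0$, then $(f^k)''(x_0)=0$ for some $k\geq n_0$, which has probability zero. By Theorem \ref{t:main}, $\Pi\nu\in\mathcal R$. Summing over $P$ and applying Lemma \ref{l:band} gives $\mu\in\mathcal R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:maps}]
The measure $\mu$ has no atoms and $(f^n)''$ is analytic. By Corollary \ref{c:C2}, it is enough to show that no iterate $f^n$ is affine. An affine self-map of an interval has zero entropy, which settles the interval case.

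On the circle, suppose that $f^n(x)=Dx+c$. Positive entropy forces $|D|\geq2$. Write a lift of $f$ as $dx+p(x)$ with $p$ periodic. Since $f$ commutes with $f^n$, the function $p(Dx+c)-Dp(x)$ is constant. Thus $\max p-\min p=|D|(\max p-\min p)$. So $p$ is constant, which was excluded.
\end{proof}

\subsection{Proof of Theorems \ref{t:ifs} and \ref{t:push}}

\begin{proof}[Proof of Theorem \ref{t:ifs}]
The measure $\mu$ has no atoms, and $\varphi_\a''$ has finitely many zeros unless $\varphi_\a$ is affine. So the probability in \eqref{e:NL} equals the probability that $\varphi_{\omega|n}$ is affine. In that event $\varphi_{\omega|n}([0,1])$ contains the common fixed point $x_*$, and $|\Pi(\omega)-x_*|\leq C_0\rho^n$. The probability of this tends to $\mu(\{x_*\})=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:push}]
The zeros of $F'$ at which $F''\neq0$ are isolated, so $F'F''\neq0$ almost everywhere. Hence $\nu$-almost every $\omega$ lies in a cylinder $[\a]$ such that $F'F''$ has no zero on $\varphi_\a([0,1])$. Invariance gives $\Pi(\nu|_{[\a]})\leq\varphi_\a\mu$. By Lemma \ref{l:band}, it suffices to show that $G\mu\in\mathcal R$ when $G$ is a $C^2$ diffeomorphism of $[0,1]$ and $H=G''/G'$ has no zeros.

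Now $G\mu$ is an ergodic measure of positive dimension for the regular IFS $\{G\circ\varphi_a\circ G^{-1}\}$. The second derivative of $G\circ\varphi_\b\circ G^{-1}$ vanishes at $G(y)$ exactly when $H(\varphi_\b(y))\varphi_\b'=H(y)$. This is impossible for long words $\b$, so \eqref{e:NL} holds.
\end{proof}

\subsection{Proof of Proposition \ref{p:sharp}}
Let $\mathcal M$ be the compact space of $\sigma$-invariant measures. Its ergodic measures form a $G_\delta$ set, and $\nu\mapsto\widehat{\Pi\nu}(\xi)$ is continuous for each $\xi$.

(1) Periodic measures are dense in $\mathcal M$, and ergodic measures of full support are residual \cite{Sig}. If $\nu$ is periodic, then $\limsup_{\xi\to\infty}|\widehat{\Pi\nu}(\xi)|=1$ by Dirichlet's theorem. So for each $j$ the open set of $\nu$ with $|\widehat{\Pi\nu}(\xi)|>1/2$ for some $\xi>j$ is dense. By Baire's theorem, some ergodic $\nu$ of full support lies in all these sets. It is not periodic and the images are disjoint, so $\Pi\nu$ has no atoms.

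(2) The set $\mathcal M'$ of measures with entropy at least $h_0$ is closed. Mixing with the uniform Bernoulli measure shows that fully supported measures with entropy greater than $h_0$ are dense in $\mathcal M'$. The Markov approximations of such a measure are ergodic and have no smaller entropy, so ergodic measures are residual in $\mathcal M'$.

We can also mix such a measure with a small atom at a fixed point of $\sigma$ and remain in $\mathcal M'$. By Wiener's lemma, the result projects to a measure which is not Rajchman. So for each $j$ the open set of $\nu\in\mathcal M'$ with $|\widehat{\Pi\nu}(\xi)|>j\psi(\xi)$ for some $\xi>j$ is dense in $\mathcal M'$. Baire's theorem finishes the proof. \qed

\section{Proof of Theorem \ref{t:main}}\label{s:main}

\subsection{Outline}
We follow a plan that goes back to Kaufman \cite{Kau2} and is used in \cite{MS,BB,BKS}. One splits $\mu$ into small pieces and rescales them. One then shows that each rescaled piece has few large Fourier coefficients, and that the rescaled frequency rarely hits one of them.

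For a general ergodic measure, two difficulties arise. The rescaled piece depends on the word that defines it, and could conspire with the rescaled frequency. Also, spectral gaps and renewal theorems are unavailable: the suspension flow of the derivative cocycle need not even be mixing \cite{QS}.

We separate the two ends of the word. Fix a large $L$, and read the digits of $\omega$ until the frequency $\xi$ has been rescaled to about $2^{3L}$. At this resolution the rescaled piece is almost determined by the \emph{last} few digits read, and it has only $2^{o(L)}$ large Fourier coefficients (Proposition \ref{p:sparse}). The \emph{first} $\O(L)$ digits move the rescaled frequency through exponentially many values, even when all later digits are frozen (Proposition \ref{p:spread}). Freezing digits distorts probabilities by subexponential factors. That would ruin an estimate of an oscillatory integral, but it is harmless in these two counting statements. As $\xi\to\infty$ with $L$ fixed, the two ends become disjoint, and the theorem follows.

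The use of conditional measures given the past, and of martingale differences in the proof of Property (E), comes from Hochman and Shmerkin \cite{HS} and Hochman \cite{Hoc2}.

\subsection{Disintegrating the measure}
From now on $\Phi$ and $\nu$ are as in Theorem \ref{t:main}, and $\E$ denotes expectation with respect to $\nu$. Let $\F_m$ be the $\sigma$-algebra generated by $(\omega_i)_{i\leq m}$, and $\T_m$ the one generated by $(\omega_i)_{i>m}$. Put
\[
d_\a=|\varphi_\a([0,1])|,\qquad d_m=d_m(\omega)=d_{\omega|m},\qquad d_0=1.
\]
The sequence $(d_m)$ is non-increasing. By \eqref{e:regular} and the chain rule, $\|\varphi_\a''/\varphi_\a'\|_\infty=\O(1)$ uniformly in $\a$. Hence
\[
|\varphi_\a'|\approx d_\a\preceq\rho^{|\a|},\qquad d_{\a\b}\approx d_\a d_\b.
\]

Let $g_\a=(\varphi_\a-\varphi_\a(0))/(\varphi_\a(1)-\varphi_\a(0))$. By the mean value theorem, $\|\log g_{\b\a}'-\log g_\a'\|_\infty\preceq d_\a$. So the limit $g_\omega=\lim_ng_{\omega_{(-n,0]}}$ exists; it is Sullivan's limit geometry \cite{Sul}. It is an $\F_0$-measurable diffeomorphism of $[0,1]$, and
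\begin{equation}\label{e:g}
g_\omega'\approx1,\qquad\|\log g_{\sigma^m\omega}'-\log g_{\omega|m}'\|_\infty\preceq\rho^m.
\end{equation}

Let $\mu_\omega$ be the conditional law of $\Pi$ given $\F_0$, and set $\lambda_\omega=g_\omega\mu_\omega$. Given $\F_m$, the law of $\Pi$ is $\varphi_{\omega|m}\mu_{\sigma^m\omega}$. Since $|\widehat{\lambda_\omega}|$ is an even function, \eqref{e:g} gives, for $\xi>0$,
\begin{equation}\label{e:cond}
\big|\E(e(\xi\Pi)\mid\F_m)\big|=\big|\widehat{\lambda_{\sigma^m\omega}}(\xi d_m)\big|+\O(\xi d_m\rho^m).
\end{equation}
The same formula holds when $m$ is a finite stopping time. For $r\in(0,1)$ we use the stopping time
\[
\tau_r(\omega)=\min\{m\geq1:d_m\leq r\}.
\]
It tends to infinity pointwise as $r\to0$.

\begin{lemma}\label{l:stop}
The following hold uniformly in $r\in(0,1)$.
\begin{enumerate}
\item $\nu\{\omega:\sigma^{\tau_r}\omega\in B\}\to0$ as $\nu(B)\to0$.
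\item $\nu\{\omega:d_{\tau_r}<sr\}\to0$ as $s\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By invariance of $\nu$,
\[
\nu\{\sigma^{\tau_r}\omega\in B\}=\int_B\#\{m\geq1:d_{\omega_{(-m,0]}}\leq r<d_{\omega_{(-m,-1]}}\}\,d\nu(\omega).
\]
Each $m$ counted here satisfies $rd_{\omega_0}\preceq d_{\omega_{(-m,0]}}\leq r$. Since $d_{\omega_{(-m-k,0]}}\preceq\rho^kd_{\omega_{(-m,0]}}$, the integrand is $\O(1+\log(1/d_{\omega_0}))$. This bound is integrable by \eqref{e:finite}, which proves (1). Statement (2) follows from (1), because $d_{\tau_r}\succeq rd_{\omega_{\tau_r}}$.
\end{proof}

Put $\delta=(\dim\mu)/10$. Fix an even integer $C_1$ such that $d_\a\leq2^{-L}$ whenever $L\geq1$ and $|\a|\geq C_1L/2$, and write
\[
M=M(L)=C_1L.
\]
An \emph{$(s,L)$-set} is a union of at most $2^{sL}$ dyadic intervals of length $2^{-L}$ in $\R$. There are countably many such sets, so it makes sense to call a random $(s,L)$-set measurable with respect to a $\sigma$-algebra. The next lemma says that positive dimension survives conditioning on the past or on the far future.

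\begin{lemma}\label{l:dim}
Let $M/2\leq N\leq M$, let $\G$ be $\F_0$ or $\T_N$, and let $U$ be a $\G$-measurable random $(3\delta,L)$-set. Then $\nu\{\Pi(\omega)\in U(\omega)\}\to0$ as $L\to\infty$, uniformly in $N$ and $U$. In particular, $\mu_\omega$ is non-atomic for almost every $\omega$.
\end{lemma}

\begin{proof}
Let $h$ be the entropy of $\nu$, and $H_N=Nh+o(N)$ the entropy of the word $\omega|N$. For both choices of $\G$, the conditional entropy of $\omega|N$ given $\G$ is $Nh$, by the chain rule. So the function
\[
I(\omega)=\log\frac{\nu([\omega|N]\mid\G)(\omega)}{\nu[\omega|N]}
\]
has mean $H_N-Nh=o(L)$. As $\E e^{-I}\leq1$, its negative part has mean at most $1$. By Markov's inequality, $e^I\leq2^{3\delta L}$ with probability tending to $1$.

Call $\a\in\A^N$ \emph{light} if the closed ball of radius $3\cdot2^{-L}$ about $\varphi_\a(0)$ has $\mu$-measure at most $2^{-9\delta L}$. Since $9\delta<\dim\mu$ and $d_\a\leq2^{-L}$, the word $\omega|N$ is light with probability tending to $1$.

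Fix a dyadic interval of length $2^{-L}$, and consider the light words $\a$ for which $\varphi_\a([0,1])$ meets it. All these images lie in the ball attached to any one of the words, so the words have total $\nu$-measure at most $2^{-9\delta L}$. Conditioning on $\G$, we obtain
\[
\nu\{\Pi\in U,\ \omega|N\text{ is light},\ e^I\leq2^{3\delta L}\}\leq2^{3\delta L}\cdot2^{3\delta L}\cdot2^{-9\delta L}\to0.
\]

For the last statement, fix $\epsilon>0$ and let $U$ be the union of the dyadic intervals of length $2^{-L}$ with $\mu_\omega$-measure at least $\epsilon$. This shows that $\mu_\omega(\{\Pi(\omega)\})\geq\epsilon$ has probability zero.
\end{proof}

\subsection{Non-concentration of derivatives}
Define
\[
S_n(\omega)=\log|\varphi_{\omega|n}'(\Pi(\sigma^n\omega))|.
\]
The chain rule gives $S_{n+m}=S_n+S_m\circ\sigma^n$. By \eqref{e:regular}, \eqref{e:finite} and the ergodic theorem, $S_n/n\to-\chi$ almost surely for some $\chi\in(0,\infty)$. The following proposition is the only place where \eqref{e:NL} is used.

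\begin{prop}\label{p:spread}
Let $U$ be a $\T_M$-measurable random $(\delta,L)$-set. Then $\nu\{S_M(\omega)\in U(\omega)\}\to0$ as $L\to\infty$, uniformly in $U$.
\end{prop}

\begin{proof}
Suppose that for arbitrarily large $L$ there is such a $U$ for which $E=\{S_M\in U\}$ has measure at least $\epsilon>0$. Let $R=\lceil2/\epsilon\rceil$. Choose $n_0$ such that the probability in \eqref{e:NL} is at most $R^{-2}/2$ for all $n\geq n_0$.

The measures of the sets $\sigma^{-in_0}E$, $0\leq i<R$, sum to at least $2$. So the measures of their pairwise intersections sum to at least $1$, and
\[
\nu(E\cap\sigma^{-n}E)\geq R^{-2}
\]
for some $n\in[n_0,Rn_0]$. Passing to a subsequence of values of $L$, we may assume that $n$ is fixed. For $\omega\in E\cap\sigma^{-n}E$, the cocycle identity gives
\begin{equation}\label{e:cocycle}
S_n(\omega)=S_M(\omega)-S_M(\sigma^n\omega)+S_n(\sigma^M\omega)\in U(\omega)-U(\sigma^n\omega)+S_n(\sigma^M\omega).
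\end{equation}
The set on the right is $\T_M$-measurable. It is a union of at most $2^{2\delta L}$ intervals of length $2^{1-L}$.

By the choice of $n_0$, there are finitely many pairs $(\a,K)$, where $\a\in\A^n$ and $K$ is a closed interval containing no zero of $\varphi_\a''$, with the following property. Outside a set of measure $2R^{-2}/3$, we have $\omega|n=\a$ and $\Pi(\sigma^n\omega)\in K$ for one of these pairs. The pairs do not depend on $L$, and $\log|\varphi_\a'|$ is bi-Lipschitz on $K$.

Pull back the set in \eqref{e:cocycle} by all of these finitely many maps. We find that, with probability at least $R^{-2}/3$, the point $\Pi(\sigma^n\omega)$ lies in a $\T_M$-measurable union of $\O(2^{2\delta L})$ dyadic intervals of length $2^{-L}$. For large $L$ this contradicts Lemma \ref{l:dim}, applied to $\sigma^n\omega$ with $N=M-n$.
\end{proof}

\subsection{Decay outside sparse frequencies}
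For a probability measure $\lambda$ on $\R$, $c\in(0,1)$ and $L\in\N$, let
\[
Z(\lambda,c,L)=\Big\{k\in\Z\cap[0,2^L):\max_{k\leq u\leq k+1}|\widehat\lambda(u)|\geq c\Big\}.
\]
Bounds for such sets were proved for self-similar measures in \cite{Kau2,Tsu}, and under general non-concentration hypotheses by Khalil \cite{Kha}. We need only a fixed threshold $c$, and for this there is a short convexity argument, similar in spirit to that of Dyatlov and Jin \cite{DJ}.

Given $\kappa\in(0,1)$, call an integer $j\geq1$ a \emph{good scale} for $\lambda$ if there are random variables $X,X'$, each with law $\lambda$, such that
\begin{equation}\label{e:good}
\kappa2^{-j}\leq|X-X'|\leq2^{-j-1}
\end{equation}
with probability at least $1-c/2$.

\begin{lemma}\label{l:convex}
There is $C=C(c,\kappa)$ such that, if at most $J$ of the scales $1,\dots,L$ are not good for $\lambda$, then
\[
\#Z(\lambda,c,L)\leq2(L+1)^C3^{J+C}.
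\]
\end{lemma}

\begin{proof}
Using the elements of $Z(\lambda,c,L)$ of one parity, choose a $1$-separated set $\Xi\subset[0,2^L]$ on which $|\widehat\lambda|\geq c$, with $\#\Xi\geq\#Z(\lambda,c,L)/2$. For $\xi\in\Xi$ let $v_\xi(x)=z_\xi e(\xi x)$, where $|z_\xi|=1$ and $\int v_\xi\,d\lambda=|\widehat\lambda(\xi)|$. For $i\in\Z$ put
\[
\mathcal C_i(\xi)=\operatorname{conv}\{v_\zeta:\zeta\in\Xi,\ |\zeta-\xi|\leq2^i\},\qquad
N_i(\xi)=\min_{V\in\mathcal C_i(\xi)}\|V\|_{L^2(\lambda)}^2.
\]
Every $V\in\mathcal C_i(\xi)$ satisfies $|V|\leq1$ and $\int V\,d\lambda\geq c$. The numbers $N_i(\xi)\in[0,1]$ are non-increasing in $i$.

Choose $K\in\N$ with $\pi2^{-K}\leq\kappa c/4$, and put $\beta=(\kappa c/8)^2$. Call $j\in\{1,\dots,L\}$ \emph{stable for $\xi$} if
\[
N_{j-K}(\xi)-N_{j+1}(\xi)<\beta.
\]
By monotonicity, at most $C=(K+1)/\beta$ scales are unstable for a given $\xi$.

\medskip\noindent\textbf{Part 1. A scale which is good and stable is not a distance.}
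Let $j$ be good, and stable for both $\xi$ and $\xi'$. We show that $|\xi-\xi'|\notin[2^{j-1},2^j]$. Suppose otherwise. Let $V\in\mathcal C_{j-K}(\xi)$ and $V'\in\mathcal C_{j-K}(\xi')$ attain the minima, and put $W=V-V'$ and $t=X'-X$. On the event \eqref{e:good},
\[
|V(X')-e(\xi t)V(X)|\leq\pi2^{-K},\qquad|V'(X')-e(\xi't)V'(X)|\leq\pi2^{-K}.
\]
On the same event $|(\xi-\xi')t|\in[\kappa/2,1/2]$, so $|e(\xi t)-e(\xi't)|\geq2\kappa$. Therefore
\[
|W(X')|+|W(X)|\geq|W(X')-e(\xi't)W(X)|\geq2\kappa|V(X)|-2\pi2^{-K}.
\]
The integral of $|V(X)|$ over the event is at least $c/2$. Integrating gives $2\|W\|_{L^2(\lambda)}\geq\kappa c-2\pi2^{-K}\geq\kappa c/2$. By the parallelogram law,
\[
\|(V+V')/2\|_{L^2(\lambda)}^2\leq\max\{N_{j-K}(\xi),N_{j-K}(\xi')\}-\beta.
\]
But $(V+V')/2$ belongs to both $\mathcal C_{j+1}(\xi)$ and $\mathcal C_{j+1}(\xi')$. This contradicts stability for one of $\xi$ and $\xi'$.

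\medskip\noindent\textbf{Part 2. Counting.}
Divide $\Xi$ into at most $(L+1)^C$ classes according to the set of unstable scales. By Part 1, the non-zero distances within one class all lie in $\bigcup_{j\in\mathcal J}[2^{j-1},2^j]$ for some set $\mathcal J$ with $\#\mathcal J\leq J+C$.

A set with this property has at most $3^{\#\mathcal J}$ points, by induction on $\#\mathcal J$. Indeed, if it has more than one point, its diameter lies in $[2^{j-1},2^j]$ for some $j\in\mathcal J$. It then splits into three sets of diameter less than $2^{j-1}$, and each of these has the same property for $\mathcal J\setminus\{j\}$.
\end{proof}

\begin{prop}\label{p:sparse}
For all $c\in(0,1)$ and $s>0$,
\[
\lim_{L\to\infty}\nu\{\omega:\#Z(\lambda_\omega,c,L)>2^{sL}\}=0.
\]
\end{prop}

\begin{proof}
Let $C_2\geq1$ bound the Lipschitz constants of all the $g_\omega$. Fix $j\geq1$, and put $r=2^{-j-1}/C_2$ and $\tau=\tau_r$. Choose $\omega$ according to $\nu$, and let $\omega'$ be a conditionally independent copy of it given $\F_\tau$. Thus $\omega'_i=\omega_i$ for $i\leq\tau$. Given $\F_0$, both
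\[
X=g_\omega(\Pi(\omega))\quad\text{and}\quad X'=g_\omega(\Pi(\omega'))
\]
have law $\lambda_\omega$. Moreover,
\[
d_\tau|Y-Y'|\preceq|X-X'|\leq2^{-j-1},
\]
where $Y=\Pi(\sigma^\tau\omega)$ and $Y'=\Pi(\sigma^\tau\omega')$. Given $\F_\tau$, these two points are independent with law $\mu_{\sigma^\tau\omega}$.

Almost every $\mu_\omega$ is non-atomic, so $(\mu_\omega\times\mu_\omega)\{|y-y'|<\eta\}\to0$ in probability as $\eta\to0$. By both parts of Lemma \ref{l:stop}, the probability that $|X-X'|<\kappa2^{-j}$ is at most $\epsilon(\kappa)$, where $\epsilon(\kappa)$ does not depend on $j$ and tends to $0$ with $\kappa$.

Let $p_j(\omega)$ be the conditional probability of this event given $\F_0$. The scale $j$ is good for $\lambda_\omega$ when $p_j(\omega)\leq c/2$. By Markov's inequality, outside a set of measure $4\epsilon(\kappa)/(cs)$, at most $sL/2$ scales $j\leq L$ have $p_j>c/2$. For such $\omega$, Lemma \ref{l:convex} gives
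\[
\#Z(\lambda_\omega,c,L)\leq2(L+1)^C3^{sL/2+C},
\]
which is at most $2^{sL}$ for large $L$. Now let $\kappa\to0$.
\end{proof}

\subsection{Fourier decay}
We can now show that $e(\xi\Pi)$ averages out even if we condition on all the digits down to a bounded multiple of the wavelength.

\begin{prop}\label{p:decay}
For every $\epsilon>0$ there is $\Lambda\geq1$ such that
\[
\limsup_{\xi\to\infty}\E\big|\E(e(\xi\Pi)\mid\F_{\tau_{\Lambda/\xi}})\big|\leq\epsilon.
\]
In particular, $\mu$ is Rajchman.
\end{prop}

\begin{proof}
Fix $c\in(0,1)$. Call a family of events depending on $L$ and $\xi$ \emph{likely} if the lower limit of their probabilities as $\xi\to\infty$ tends to $1$ as $L\to\infty$. For large $\xi$ put
\[
r=2^{3L}e^{\chi M}/\xi,\qquad m=M+\tau_r(\sigma^M\omega),\qquad d'=d_{\omega_{(M,m]}},\qquad u=\xi d_m.
\]
Then $m$ is a stopping time for $(\F_n)$, and both $m$ and $d'$ are $\T_M$-measurable.

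By the mean value theorem, $d_m=|\varphi_{\omega|M}'(y)|d'$ for some $y\in\varphi_{\omega_{(M,m]}}([0,1])$. This interval has length at most $r$ and contains $\Pi(\sigma^M\omega)$. Hence
\begin{equation}\label{e:u}
\log u=S_M+\log(\xi d')+\O(r).
\end{equation}
Here $\log(\xi d')=3L\log2+\chi M-\log(r/d')$. By the ergodic theorem and Lemma \ref{l:stop}(2), it is likely that
\begin{equation}\label{e:range}
2^{2L}\leq u<2^{4L}.
\end{equation}

The random set $Z(\omega)=Z(\lambda_\omega,c,4L)$ is $\F_0$-measurable and takes finitely many values. So it agrees with a function of finitely many past coordinates outside a set of arbitrarily small measure. Together with Proposition \ref{p:sparse}, this gives $K=K(L)$ and a set $Z'(\omega)\subset\Z$, depending only on $\omega_{(-K,0]}$, such that
\[
\#Z'\leq2^{\delta L/2}\text{ everywhere},\qquad\nu\{Z\neq Z'\}\to0\text{ as }L\to\infty.
\]
By Lemma \ref{l:stop}(1), and since $m\to\infty$ with $\xi$, it is likely that
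\begin{equation}\label{e:local}
Z(\sigma^m\omega)=Z'(\sigma^m\omega)\quad\text{and}\quad m-K\geq M.
\end{equation}

Let $U(\omega)$ be empty if $m-K<M$. Otherwise, let it be the union of the dyadic intervals of length $2^{-L}$ that come within $2^{-L-1}$ of a point
\[
\log k-\log(\xi d'),\qquad k\in Z'(\sigma^m\omega),\ k\geq2^{2L}.
\]
When $m-K\geq M$, the set $Z'(\sigma^m\omega)$ depends only on digits $\omega_i$ with $i>M$. So for large $L$, $U$ is a $\T_M$-measurable random $(\delta,L)$-set. By Proposition \ref{p:spread}, it is likely that $S_M\notin U$.

Suppose that \eqref{e:range} and \eqref{e:local} hold and that $|\widehat{\lambda_{\sigma^m\omega}}(u)|\geq c$. Then $k=\lfloor u\rfloor$ belongs to $Z'(\sigma^m\omega)$, and $0\leq\log u-\log k\leq2^{-2L}$. For large $\xi$, \eqref{e:u} then gives $S_M\in U$. It is therefore likely that $|\widehat{\lambda_{\sigma^m\omega}}(u)|<c$. By \eqref{e:cond}, it is likely that
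\[
|\E(e(\xi\Pi)\mid\F_m)|\leq2c\quad\text{and}\quad u<2^{4L}.
\]

Fix $L$ so that this event has probability at least $1-c$ for all large $\xi$, and take $\Lambda=2^{4L}$. On the event, $\tau\coloneqq\tau_{\Lambda/\xi}\leq m$. Since $\{\tau\leq m\}\in\F_\tau$, the tower property gives
\[
\E|\E(e(\xi\Pi)\mid\F_\tau)|\leq\nu\{\tau>m\}+\E|\E(e(\xi\Pi)\mid\F_m)|\leq4c.
\]
Taking $c\leq\epsilon/4$ proves the first assertion. The second follows because $\widehat\mu(\xi)=\E\,e(\xi\Pi)$ and $|\widehat\mu|$ is even.
\end{proof}

\subsection{Equidistribution}
It remains to prove Property (E). By Weyl's criterion and complex conjugation, it suffices to show that
\begin{equation}\label{e:weyl}
\frac1N\sum_{n\leq N}z_ne(\xi_n\Pi)\to0\quad\text{almost surely},
\end{equation}
where $\xi_n=t\theta^n$ with $t>0$, and $(z_n)$ is a fixed sequence with $|z_n|=1$.

Fix $\epsilon>0$ and take $\Lambda$ from Proposition \ref{p:decay}. Implied constants may now depend on $\Lambda$ and $\theta$. Discarding finitely many terms, we assume that $\xi_n>3\Lambda$ for all $n\geq1$. For $v\in[0,1]$ put
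\[
\tau_{n,v}=\tau_{\Lambda e^v/\xi_n},\qquad Y_{n,v}=\E(e(\xi_n\Pi)\mid\F_{\tau_{n,v}}),\qquad B_n=\int_0^1|Y_{n,v}|\,dv.
\]
Since $\tau_{n,v}\leq\tau_{n,0}$, Proposition \ref{p:decay} gives $\limsup_n\E B_n\leq\epsilon$. The average over $v$ will provide continuity in Part 2.

\medskip\noindent\textbf{Part 1. Martingale differences.}
Let $\Delta_{n,v}=e(\xi_n\Pi)-Y_{n,v}$ and $\Delta_n=\int_0^1\Delta_{n,v}\,dv$. If $n'-n\geq1/\log\theta$, then $\tau_{n,v}\leq\tau_{n',v'}$ for all $v,v'$. In that case $\Delta_{n,v}$ is within $\O(\xi_n/\xi_{n'})$ of an $\F_{\tau_{n',v'}}$-measurable function, while $\Delta_{n',v'}$ has conditional mean zero given $\F_{\tau_{n',v'}}$. Hence
\[
|\E\,\Delta_n\overline{\Delta_{n'}}|\preceq\theta^{-|n-n'|},\qquad\text{so}\qquad\E\Big|\sum_{n\leq N}z_n\Delta_n\Big|^2\preceq N.
\]
By the Borel--Cantelli lemma along the squares, and since $|\Delta_n|\leq2$, the averages $N^{-1}\sum_{n\leq N}z_n\Delta_n$ tend to $0$ almost surely. Therefore, almost surely,
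\begin{equation}\label{e:B}
\limsup_{N\to\infty}\Big|\frac1N\sum_{n\leq N}z_ne(\xi_n\Pi)\Big|\leq\limsup_{N\to\infty}\frac1N\sum_{n\leq N}B_n.
\end{equation}

\medskip\noindent\textbf{Part 2. The averages of $B_n$ converge.}
Define
\[
a(\omega)=-\log\big|g_{\sigma^{-1}\omega}(\varphi_{\omega_0}([0,1]))\big|\geq0,\qquad A_m(\omega)=\sum_{i=1}^ma(\sigma^i\omega).
\]
The function $a$ is integrable by \eqref{e:finite} and \eqref{e:g}. Since $d_m/d_{m-1}=|g_{\omega|m-1}(\varphi_{\omega_m}([0,1]))|$, \eqref{e:g} gives $\log(d_{m-1}/d_m)=a(\sigma^m\omega)+\O(\rho^m)$. Summing, there is a bounded function $\Gamma$ with
\begin{equation}\label{e:dm}
-\log d_m=A_m(\omega)+\Gamma(\omega)+\O(\rho^m).
\end{equation}
In particular $\int a\,d\nu>0$. Let
\[
\Psi(\omega,y)=\big|[0,1]\cap[y,y+a(\omega))\big|\cdot\big|\widehat{\lambda_\omega}(\Lambda e^y)\big|.
\]
As a function of $y$, this is bounded by $1$, vanishes outside $[-a(\omega),1]$, and has Lipschitz constant $\O(1)$.

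We have $\tau_{n,v}=m$ exactly when $\log(\xi_nd_m/\Lambda)\leq v<\log(\xi_nd_{m-1}/\Lambda)$. Put $y_0=\log(t/\Lambda)-\Gamma(\omega)$. By \eqref{e:cond} and \eqref{e:dm}, the contribution of these $v$ to $B_n$ is $w_{n,m}+\O(\rho^m)$, where
\[
w_{n,m}=\Psi(\sigma^m\omega,\ y_0+n\log\theta-A_m(\omega)).
\]
Both the contribution and $w_{n,m}$ vanish unless $d_m\preceq1/\xi_n$, which forces $m\to\infty$ as $n\to\infty$. So almost surely
\[
B_n=\sum_{m\geq1}w_{n,m}+o(1).
\]

Let $\overline\Psi(\omega,y)=\sum_{n\in\Z}\Psi(\omega,y+n\log\theta)$, a function on $\Omega\times(\R/\Z\log\theta)$. Its supremum and its Lipschitz constant in $y$ are $\O(1+a(\omega))$. The map $(\omega,y)\mapsto(\sigma\omega,y-a(\sigma\omega))$ preserves the product of $\nu$ and Haar measure. By the ergodic theorem, for almost every $\omega$ the averages
\begin{equation}\label{e:avg}
\frac1k\sum_{m=1}^k\overline\Psi(\sigma^m\omega,y-A_m(\omega))
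\end{equation}
converge for almost every $y$. Their Lipschitz constants are $\O(1+A_k/k)$, and so are bounded in $k$. Hence they converge for every $y$, and in particular for $y=y_0$.

Put $\alpha=\int a\,d\nu/\log\theta$. Almost surely $A_m=m\int a\,d\nu+o(m)$ and $a(\sigma^m\omega)=o(m)$, so $w_{n,m}\neq0$ implies $n=\alpha m+o(m)$. The $w_{n,m}$ are non-negative. Thus, for any $\eta>0$ and large $N$, the sum $\sum_{1\leq n\leq N}\sum_mw_{n,m}$ lies, up to a bounded error, between the two sums
\[
\sum_{m\leq(1\pm\eta)N/\alpha}\overline\Psi(\sigma^m\omega,y_0-A_m(\omega)).
\]
By the convergence of \eqref{e:avg}, the averages $N^{-1}\sum_{n\leq N}B_n$ converge almost surely.

\medskip\noindent\textbf{Part 3. Conclusion.}
By bounded convergence, the limit found in Part 2 has expectation at most $\limsup_n\E B_n\leq\epsilon$. So the left side of \eqref{e:B} has expectation at most $\epsilon$. It does not depend on $\epsilon$, and therefore vanishes almost surely. This proves \eqref{e:weyl}, and completes the proof of Theorem \ref{t:main}. \qed

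\section{Future directions}\label{s:future}

Proposition \ref{p:sharp} rules out a rate of decay for $\mu$ itself. It does not rule out the quantitative equidistribution properties that Baker and Banaji deduce from polynomial decay \cite[Section~2.4]{BB}. These concern only the null sets of $\mu$, and can hold without Fourier decay, as Chow and Yu's recent proof of Velani's conjecture for the Cantor measure illustrates \cite{CY}.

\begin{question}
Is every measure in Theorem \ref{t:maps} absolutely continuous with respect to a measure with polynomial Fourier decay? Failing this, does it satisfy a zero--one law for $\|b^nx-\gamma\|\leq\psi(n)$?
\end{question}

In the plane, our counting lemma would require the conditional measures to avoid lines, which may fail when $\mu$ is carried by a family of curves.

\begin{question}
Let $\mu$ be an ergodic measure of positive entropy for a complex polynomial of degree at least two, and suppose that $\mu$ gives no mass to any line. Is $\mu$ Rajchman?
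\end{question}

Finally, Lemmas \ref{l:stop} and \ref{l:dim} depend on the moment conditions \eqref{e:finite}.

\begin{question}
Does Theorem \ref{t:gauss} remain true when the Lyapunov exponent is infinite?
\end{question}

\end{document}
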